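\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Wave condensation in graded-index fibers\\ with random mode coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
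\maketitle

\begin{abstract}
We study the long range behavior of a weakly nonlinear beam in a fiber with parabolic index profile and infinitely many modes. The beam obeys the resonant system of the cubic Schr\"odinger equation in a two-dimensional harmonic trap, and it is mixed at random ranges by random unitary maps within each group of degenerate modes. The mixing moves no power between groups and leaves every Sobolev norm of the oscillator unchanged. We prove that, however rare it is, it has two consequences for every input of finite energy that excites more than one group. First, all the power condenses in the lowest group allowed by the resonances, which is the fundamental mode for a generic input. Second, all the excess energy escapes to infinitely high modes, so the Sobolev norms above the energy level diverge. Both limits hold almost surely, along a set of ranges of density one. The proof classifies the stationary measures of the dynamics, and it involves no kinetic approximation, frequency cutoff or smallness assumption.
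\end{abstract}

\section{Introduction}
Multimode optical fibers are used in communications, imaging and high power lasers. In a graded-index fiber the index of refraction is parabolic, so the modes form degenerate groups with equally spaced wavenumbers. At low power the groups propagate independently. At higher power the Kerr effect couples them through exact four-wave resonances, and a speckled beam is seen to reorganize into a nearly Gaussian one. This is known as beam self-cleaning \cite{krupa,pourbeyram}.

The phenomenon has been interpreted as a condensation of classical waves \cite{connaughton,fusaro}. The thermodynamic argument, which goes back to \cite{zakharov,pomeau}, is that the energy tends to be shared among all the modes. If there are infinitely many of them, the high modes can carry the energy with a vanishing amount of power, and all the power should end in the ground state. Fusaro et al.\ \cite{fusaro} argued, with a formal kinetic equation and simulations, that random mode coupling drives the condensation in fibers. The open problem is to deduce condensation from the wave dynamics itself; see the discussion in \cite[section 1.3]{biasigerard}.

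The rigorous results that we know are of four kinds. Condensation is proved for isotropic wave kinetic equations \cite{escobedo,staffilani}, but these are derived from the Schr\"odinger equation only while their solutions remain regular \cite{denghani}. Equilibrium measures of discretized equations concentrate near ground states as the mesh is refined \cite{chatterjee,hannani}; there the number of modes tends to infinity only after equilibrium is reached. Complete condensation holds for an effective equation in which the energy is dissipated \cite{chenmezher}. Closest to our result, Biasi \cite{biasi} and Biasi and G\'erard \cite{biasigerard} proved complete condensation at conserved energy for explicit solutions of resonant systems whose coefficients are designed to be solvable. The related results on growth of Sobolev norms for the cubic equation, such as \cite{ckstt,xichen}, also construct particular solutions.

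We consider the resonant system of the Kerr nonlinearity itself, which is the continuous resonant equation of \cite{fgh,ght}, with all its modes. The disorder is modeled by random unitary mixing within the groups, as is customary in fiber optics \cite{mecozzi}. We prove complete condensation for every input of finite energy and for arbitrarily rare mixing. The main step shows that a stationary state of finite energy produces no entropy. This strategy is that of Fritz, Funaki and Lebowitz \cite{ffl} for lattice systems, where translation invariance controls the entropy flux from infinity. No such invariance is available here. We control the flux by observing the field through a small Gaussian noise and differentiating the mutual information, as in \cite{gsv}. The resulting balance is an infinite-dimensional analogue of the relation between relative entropy and volume contraction for stochastic flows \cite{baxendale}. The lowest group is then selected with Herman's subharmonicity argument \cite{herman} and an averaging argument from the theory of stochastic persistence \cite{benaim}.

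Section \ref{sec:form} sets up the model and section \ref{sec:results} gives the results. Section \ref{sec:ideal} collects properties of the deterministic flow. The stationary states are classified in section \ref{sec:random} and condensation is proved in section \ref{sec:select}. Section \ref{sec:sum} is a summary.

\section{Formulation of the problem}\label{sec:form}
In dimensionless variables, the envelope $\psi(z,x)$ of the beam at range $z$ and transverse position $x\in\RR^2$ solves
\begin{equation}\label{eq:nls}
i\partial_z\psi=H\psi+\varepsilon|\psi|^2\psi,\qquad H=\tfrac12(-\Delta+|x|^2)-1 .
\end{equation}
The eigenvalues of $H$ are the integers $j\in\NN=\{0,1,\dots\}$. The eigenspace $E_j$, called the $j$-th mode group, has complex dimension $j+1$, and $E_0$ is spanned by the fundamental mode $e^{-|x|^2/2}$. We write $\Pi_j$ for the projection on $E_j$, and $\Pi_{<N}$, $\Pi_{\ge N}$ for the corresponding sums. We regard $L^2=L^2(\RR^2;\mathbb C)$ as a real Hilbert space, with $(f,g)=\re\int f\bar g$ and norm $\|\cdot\|$. With $u_j=\Pi_ju$ and $P_j=\|u_j\|^2$, the power, the energy and the Sobolev norms are
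\[
M(u)=\sum_jP_j,\qquad \cE(u)=\sum_jjP_j,\qquad \|u\|_{\cH^s}^2=\sum_j(1+j)^sP_j .
\]

On the range scale $1/\varepsilon$ only the resonant interactions survive \cite{ght}, and the field $e^{izH/\varepsilon}\psi(z/\varepsilon)$ is described by
\begin{equation}\label{eq:cr}
\partial_zu=X(u)=-iT(u,u,u),\qquad T(f,g,h)=\sum_{a-b+c=j}\Pi_j\big(f_a\,\overline{g_b}\,h_c\big).
\end{equation}
This equation has a global flow $\Phi_z$ on $L^2$ that conserves $M$ and $\cE$, as recalled in section \ref{sec:ideal}. The sign of the nonlinearity in \eqref{eq:cr} is immaterial, since complex conjugation reverses it.

Perturbations of the fiber that vary slowly on the scale of the linear period couple only degenerate modes \cite{fusaro}. We model them by cutting the fiber into ideal sections, joined by elements of the compact group
\[
G=\prod_{j\ge0}U(E_j).
\]
The junctions $R_n$ have the Haar distribution on $G$. The section lengths $\tau_n$ have a common bounded density, supported in an interval $[0,L]$. All these variables are independent. The density is otherwise arbitrary, so the sections may be as long as we wish. With $z_n=\tau_0+\dots+\tau_{n-1}$ and a deterministic input $u^0$, the field is
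\begin{equation}\label{eq:model}
u(z)=\Phi_{z-z_n}(R_nu^n)\quad\text{for } z_n<z\le z_{n+1},\qquad u^{n+1}=\Phi_{\tau_n}(R_nu^n).
\end{equation}
The junctions preserve every $P_j$. Thus $M$ and $\cE$ are constant, and only the nonlinearity moves power between groups. We want to determine the distribution of the power as $z\to\infty$.

\section{Statement of results}\label{sec:results}
The resonances impose a selection rule. Call $S\subset\NN$ closed if it contains $a-b+c$ whenever $a,b,c\in S$ and $a-b+c\ge0$. By considering two elements at minimal distance, we see that a nonempty closed set is a singleton or a progression $j_0+q\NN$ with $0\le j_0<q$. For closed $S$, the space $L^2_S=\bigoplus_{j\in S}E_j$ is invariant under $G$ and under $\Phi_z$, for all real $z$. Therefore the smallest closed set $S(u)$ that contains $\{j:u_j\neq0\}$ is conserved. We let
\[
j_0=\min S(u^0).
\]
If the input excites several groups, $j_0$ is the remainder of any excited index modulo the greatest common divisor of the differences of these indices. In particular, $j_0=0$ when the input excites the fundamental mode or two consecutive groups.

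\subsection{Condensation of the power}
The main result says that the selection rule is the only obstruction to condensation.

\begin{theorem}\label{thm:main}
Let $u^0\in\cH^1$ be nonzero. With probability one, the field \eqref{eq:model} satisfies
\[
\lim_{Z\to\infty}\frac1Z\int_0^Z\|u(z)-\Pi_{j_0}u(z)\|^2\,dz=0 .
\]
\end{theorem}

When $j_0=0$, the intensity $|u(z,x)|^2$ is therefore close in $L^1$ to $\pi^{-1}Me^{-|x|^2}$ at most ranges. The theorem carries over to \eqref{eq:nls} in the weakly nonlinear limit, as shown in Appendix \ref{ap:nls}.

\begin{corollary}\label{cor:nls}
Let $\psi^\varepsilon$ solve \eqref{eq:nls} with nonzero input $u^0\in\cH^1$, and with the junctions $R_n$ applied at the ranges $z_n/\varepsilon$. With probability one,
\[
\lim_{Z\to\infty}\lim_{\varepsilon\to0}\frac1Z\int_0^Z\|\Pi_{j_0}\psi^\varepsilon(z/\varepsilon)\|^2\,dz=M(u^0).
\]
\end{corollary}

\subsection{Transfer of energy to the high modes}
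The condensate has energy $j_0M$, and the rest of the energy leaves every finite set of modes.

\begin{corollary}\label{cor:growth}
Suppose that $u^0\in\cH^1$ excites at least two groups. With probability one there is a set $\mathcal Z\subset(0,\infty)$ of density one such that, as $z\to\infty$ in $\mathcal Z$,
\[
P_{j_0}(z)\to M,\qquad \sum_{j>m}jP_j(z)\to\cE-j_0M>0,\qquad \|u(z)\|_{\cH^s}\to\infty,
\]
for all $m\ge j_0$ and all $s>1$.
\end{corollary}

\subsection{Stationary states}
These results rest on the following classification.

\begin{theorem}\label{thm:stat}
Every probability measure on $\cH^1$ that is stationary for the Markov chain $(u^n)$ is carried by $\bigcup_jE_j$.
\end{theorem}

\begin{remark}
The disorder cannot be removed. Equation \eqref{eq:cr} is invariant under translations in $x$ \cite{ght}, so an off-axis Gaussian, which excites all the groups, evolves only by a phase. On the other hand, the theorems give no rate, and they do not exclude rare excursions away from the condensate. They concern an unbounded parabolic profile. A fiber with finitely many modes cannot in general condense completely, because it must store the excess energy.
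\end{remark}

\section{Analysis in ideal fibers}\label{sec:ideal}
The basic properties of \eqref{eq:cr} are known \cite{fgh,ght}. We derive here the forms in which we use them.

\subsection{Space-time estimates}
The eigenfunctions of $H$ in two dimensions satisfy $\|f\|_{L^\infty}\le C\|f\|$, with $C$ independent of the eigenvalue \cite{kochtataru}. Thus, the kernel of $\Pi_j$ obeys
\begin{equation}\label{eq:kernel}
\Pi_j(x,x)\le C,\qquad \int\Pi_j(x,x)\,dx=j+1 .
\end{equation}
Let $\wt f(s,x)=e^{-isH}f(x)$ and $\langle F\rangle=\frac1{2\pi}\int_0^{2\pi}\!\int_{\RR^2}F\,dx\,ds$, and write $\|F\|_p=\langle|F|^p\rangle^{1/p}$. For $\Psi\in L^2(\RR^2\times\RR^2)$, let $\wt\Psi$ be obtained by applying $e^{-isH}$ in both variables. Then
\begin{equation}\label{eq:trace}
\|\wt\Psi(s,x,x)\|_2\le C\|\Psi\|_{L^2(\RR^4)} .
\end{equation}
Indeed, by Parseval's identity in $s$ we may suppose that $\Psi$ is an eigenfunction of the oscillator on $\RR^4$. In the coordinates $x_\pm=(x\pm x')/\sqrt2$ we have $\Psi=\sum_\alpha\phi_\alpha(x_+)\psi_\alpha(x_-)$, where $(\phi_\alpha)$ is an orthonormal eigenbasis of $H$ and each $\psi_\alpha$ lies in a single group. The squared norm on $\{x_-=0\}$ is $\sum|\psi_\alpha(0)|^2\le C\sum\|\psi_\alpha\|^2$, by \eqref{eq:kernel}.

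Let $\rho=(1+|x|^2)^{1/2}$. We take $\Psi=f\otimes f$ in \eqref{eq:trace}, and use that conjugation by $e^{-isH}$ rotates the pair $(x,-i\nabla)$. With interpolation, this gives
\begin{equation}\label{eq:strich}
\|\wt f\|_4\le C\|f\|,\qquad \|\rho\wt f\|_p\le C\|f\|_{\cH^1},\quad 2\le p\le4 .
\end{equation}

\subsection{The resonant flow}
We have $\int T(f_1,f_2,f_3)\bar f_4=\langle\wt f_1\overline{\wt f_2}\wt f_3\overline{\wt f_4}\rangle$. Hence $X=-i\nabla\mathcal V$, with $\mathcal V(u)=\frac14\langle|\wt u|^4\rangle$, is a bounded cubic Hamiltonian vector field on $L^2$. Its flow conserves $M$, so it is global, and it is symplectic. For $z$ and $u$ in bounded sets, $\Phi_z(u)$ extends to a bounded holomorphic map on a uniform neighborhood in the complexified space.

The truncated fields
\[
X_N(u)=\Pi_{<N}X(\Pi_{<N}u)
\]
are Hamiltonian as well. Their flows conserve $M$ and $\cE$, and converge to $\Phi_z$ in $L^2$. Fatou's lemma gives $\cE(\Phi_zu)\le\cE(u)$, and reversing $z$ gives equality.

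Let $A=\alpha+\beta H$ with real $\alpha,\beta$, and suppose that $Au\in L^2$. We differentiate in $\theta$ the identities $\mathcal V(e^{i\theta A}u)=\mathcal V(u)$ and $X(e^{i\theta A}u)=e^{i\theta A}X(u)$, and use that $iDX(u)$ is symmetric. We get
\begin{equation}\label{eq:noether}
(X(u),Au)=0,\qquad AX(u)=-iDX(u)(iAu),\qquad (DX(u)w,Au)=-(w,AX(u))
\end{equation}
for all $w\in L^2$. Expanding both sides also gives, for all $u,u'\in L^2$,
\begin{equation}\label{eq:twopoint}
(X(u)-X(u'),u-u')=\tfrac12\im\big\langle(\wt u^{\,2}+\wt u'^{\,2})\,\overline{(\wt u-\wt u')}^{\,2}\big\rangle .
\end{equation}

\subsection{Exchange of power between three groups}
The function $e_j=(x_1+ix_2)^je^{-|x|^2/2}$ belongs to $E_j$, and
\begin{equation}\label{eq:nonzero}
\int e_a\overline{e_b}\,e_c\overline{e_j}\,dx>0\qquad\text{if } a-b+c=j .
\end{equation}
Let $S$ be a progression of step $q$. For $b\in S$ with $b\ge q$, put
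\[
w_b(u)=\int u_b^2\,\overline{u_{b-q}}\,\overline{u_{b+q}}\,dx,\qquad Z_b=-i\nabla\re w_b .
\]
Let $R_\theta\in G$ multiply each $u_j$ by $e^{i\theta_j}$, and let $d\theta$ be the Haar measure on these phases. The function $\re w_b$ is a Fourier component of $\mathcal V(R_\theta u)$, so
\begin{equation}\label{eq:Zb}
Z_b(u)=2\int\cos(2\theta_b-\theta_{b-q}-\theta_{b+q})\,R_\theta^{-1}X(R_\theta u)\,d\theta .
\end{equation}
A direct computation shows that the derivative along $Z_b$ of a function $\varphi$ of the powers is
\begin{equation}\label{eq:exchange}
Z_b\varphi=2\,(\im w_b)\,\cD_b\varphi,\qquad \cD_b=\partial_{P_{b-q}}-2\partial_{P_b}+\partial_{P_{b+q}} .
\end{equation}
By \eqref{eq:nonzero} and the transitivity of $U(E_j)$ on spheres,
\begin{equation}\label{eq:kappa}
\int_G\big(\im w_b(Ru)\big)^2dR=\kappa_bP_{b-q}P_b^2P_{b+q},\qquad\kappa_b>0 .
\end{equation}

\section{Analysis in randomly coupled fibers}\label{sec:random}
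In this section we prove Theorem \ref{thm:stat}. We denote by $(\tau,R)$ a copy of $(\tau_0,R_0)$.

\subsection{Spreading over the groups}
\begin{lemma}\label{lem:spread}
For every $u^0$ and $j\in S(u^0)$ there is $n_0$ such that, almost surely, $\Pi_ju^n\ne0$ for all $n\ge n_0$.
\end{lemma}

\begin{proof}
Suppose that $u_a,u_b,u_c\neq0$ and $j=a-b+c\ge0$. By iteration, it suffices to show that $\Pi_j\Phi_\tau(Ru)\ne0$ almost surely. Since $\tau$ has a density, we need only check that the analytic function $z\mapsto\Pi_j\Phi_z(Ru)$ is not identically zero. This is clear if $u_j\ne0$.

If $u_j=0$, then $b\notin\{a,c\}$. The derivative at $z=0$ is $\Pi_jX(Ru)$, a real analytic function of the components $a,b,c$ of $R$ when the others are fixed. One of its Fourier coefficients in the phases of these components is a nonzero multiple of $\Pi_j[(Ru)_a\overline{(Ru)_b}(Ru)_c]$. By \eqref{eq:nonzero} this is not identically zero, so $\Pi_jX(Ru)\neq0$ for almost every $R$.
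\end{proof}

Suppose that Theorem \ref{thm:stat} is false. Since $S(u)$ and $\|u\|_{\cH^1}$ are conserved, conditioning gives a stationary measure under which $S(u)$ is a fixed progression $S$, and $u$ belongs to
\[
\cK=\{u\in L^2_S:\|u\|_{\cH^1}\le K_0\}
\]
for some $K_0$. This set is compact in $L^2$, and invariant under $G$ and $\Phi_z$. Let $\mu$ be the law of $Ru$, and let $\mu_z=(\Phi_z)_*\mu$. Then $\mu$ is $G$-invariant, and
\begin{equation}\label{eq:stat}
\int F\,d\mu=\EE\int F\,d\mu_\tau\qquad\text{for every $G$-invariant } F\ge0 .
\end{equation}
By Lemma \ref{lem:spread} and stationarity, $P_j>0$ for all $j\in S$, $\mu$-almost surely. We show in sections \ref{sec:balance}--\ref{sec:conserv} that $\mu_z=\mu$, and in section \ref{sec:equip} that this is impossible.

\subsection{Entropy balance}\label{sec:balance}
Call a map $Y:\cK\to\Pi_{<m}L^2_S$, with $m$ finite, admissible if it commutes with $G$, and if $Y$ and $\dot Y(u)=\partial_zY(\Phi_zu)|_{z=0}$ are continuous. We first take $Y=0$. Another choice is needed in section \ref{sec:conserv}.

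Let $u$ have a law $\nu$ on $\cK$. Let $\xi$ be a white noise on $L^2_S$, meaning that its coordinates in a real orthonormal eigenbasis are independent standard Gaussians. Let $\zeta$ be one more standard Gaussian, with $u,\xi,\zeta$ independent. For $0<h<1$ we observe
\begin{equation}\label{eq:obs}
y=\hat u+h\xi,\qquad \hat u=u+h\zeta Y(u).
\end{equation}
Let $Q_\nu$ be the law of $y$ on $\prod_{j\in S}E_j$. Let $(u',\zeta',\xi')$ be a replica of $(u,\zeta,\xi)$: given $y$, the two triples are independent and have the same law. Note that $\xi'-\xi=(\hat u-\hat u')/h$ belongs to $L^2$. We define the entropy flux
\begin{equation}\label{eq:flux}
J_h(\nu)=\frac12\,\EE\Big(\frac{X(u)-X(u')}h+\zeta\dot Y(u)-\zeta'\dot Y(u'),\ \xi'-\xi\Big),
\end{equation}
and write $\KL$ for the relative entropy.

\begin{lemma}\label{lem:balance}
For every admissible $Y$,
\[
\EE\,\KL(\mu_\tau|\mu)\le\liminf_{h\to0}\int_0^L|J_h(\mu_z)|\,dz .
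\]
\end{lemma}

\begin{proof}
Let $\gamma_{\hat u}$ be the law of $y$ given $\hat u$, and let $I(\nu)=\EE\,\KL(\gamma_{\hat u}|Q_\nu)$ be the mutual information. It is at most $\EE\|\hat u\|^2/(2h^2)$. The function $F(u)=\EE_\zeta\KL(\gamma_{\hat u}|Q_\mu)$ is $G$-invariant, and the chain rule gives $\int F\,d\nu=I(\nu)+\KL(Q_\nu|Q_\mu)$. Thus \eqref{eq:stat} reads
\begin{equation}\label{eq:KLI}
\EE\,\KL(Q_{\mu_\tau}|Q_\mu)=I(\mu)-\EE\,I(\mu_\tau).
\end{equation}

Now let $u$ move with the flow, with $\zeta$ fixed, and keep first only finitely many coordinates of $\hat u$ and $y$. The mutual information is then the differential entropy of $y$, up to a constant. The density $f$ of $y$ satisfies $\nabla\log f(y)=(\EE[\hat u|y]-y)/h^2$. Since $\xi$ is independent of $\partial_z\hat u$, the derivative of the entropy in $z$ is
\[
-\EE\big(\partial_z\hat u,\nabla\log f(y)\big)=h^{-2}\,\EE\big(\partial_z\hat u,\hat u-\EE[\hat u|y]\big).
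\]
We integrate in $z$ and let the number of coordinates tend to infinity. The informations converge monotonically, and the conditional expectations converge as martingales. We may then replace $\EE[\hat u|y]$ by $\hat u'$ and symmetrize in the replicas, which gives
\[
I(\mu_\tau)-I(\mu)=\int_0^\tau J_h(\mu_z)\,dz .
\]
As $h\to0$, $Q_\nu\to\nu$ weakly for the product topology. The lemma follows from \eqref{eq:KLI}, the joint lower semicontinuity of $\KL$ and Fatou's lemma.
\end{proof}

\subsection{Role of the high modes}
Let $J_{h,N}$ be defined by \eqref{eq:flux}, with $X$ replaced by $X_N$ and with $\dot Y$ unchanged. The next lemma, proved in Appendix \ref{ap:tail}, says that no entropy comes from infinite frequency. This is where the finite energy is used quantitatively.

\begin{lemma}\label{lem:tail}
For every admissible $Y$ there is $C$ such that, for all large dyadic $N$,
\[
\liminf_{h\to0}\int_0^L|J_h(\mu_z)-J_{h,N}(\mu_z)|\,dz\le CN^{-1/12}.
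\]
\end{lemma}

For fixed $N$, the flux $J_{h,N}(\nu)$ is bounded uniformly in $h$ and $\nu$, because $X_N$ is Lipschitz on $\cK$ and only finitely many Gaussian coordinates occur. The two lemmas therefore give
\begin{equation}\label{eq:master}
\EE\,\KL(\mu_\tau|\mu)\le CN^{-1/12}+\limsup_{h\to0}\int_0^L|J_{h,N}(\mu_z)|\,dz<\infty .
\end{equation}
So $\mu_z\ll\mu$ for a set of $z$ of positive Lebesgue measure. Complex conjugation exchanges $\Phi_z$ and $\Phi_{-z}$. It preserves $\mu$, which is a mixture of products of uniform measures on spheres. For the same $z$ we thus have $\mu_{-z}\ll\mu$, that is, $\mu\ll\mu_z$. The ranges $z$ for which $\mu_z$ and $\mu$ are equivalent form a group, so Steinhaus' theorem yields
\begin{equation}\label{eq:quasi}
\mu_z\text{ is equivalent to }\mu\text{ for all }z\in\RR .
\end{equation}

\subsection{Small noise limit}
For $u\in\cK$, define on $L^2_S\oplus\RR$ the quadratic form
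\[
B_N(u)[v,t]=\big(DX_N(u)(v+tY(u))-t\dot Y(u),\,v\big),
\]
and let $B(u)$ be the same form with $X$ in place of $X_N$. We identify the forms with symmetric operators. The operator $B_N(u)$ has finite rank, and it has trace zero because $X_N$ is divergence free. Define also the space
\[
\cN(u)=\big\{(v,(Y(u),v)):\ v=(\alpha+\beta H)u\in L^2,\ \alpha,\beta\in\RR\big\},
\]
which has dimension at most two and accounts for the two conservation laws.

\begin{lemma}\label{lem:limit}
Let $\nu=\mu_z$. Then
\[
\limsup_{h\to0}|J_{h,N}(\nu)|\le2\int\|B_N(u)|_{\cN(u)}\|\,d\nu ,
\]
where the norm is that of the restricted quadratic form.
\end{lemma}

\begin{proof}
Write $\Xi=(\xi,\zeta)$ and $\Xi'=(\xi',\zeta')$. Each coordinate of $u-u'$ is of order $h$ and $\cK$ is compact, so $u-u'\to0$ in probability. Since $u$ and $u'$ both have law $\nu$, Lusin's theorem gives $f(u)-f(u')\to0$ in probability for every measurable $f$.

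\emph{Step 1: the limit.} We have $(u-u')/h=\xi'-\xi+\zeta'Y(u')-\zeta Y(u)$. Taylor expansion of $X_N$, which depends on finitely many coordinates, gives
\[
J_{h,N}(\nu)=\tfrac12\EE\,B_N(u)[\Xi'-\Xi]+o(1)=-\EE\,(\Xi,B_N(u)\Xi')+o(1).
\]
Here we used that $\EE\,B_N(u)[\Xi]=\EE\Tr B_N(u)=0$, and that $B_N(u)[\Xi']$ may be replaced by $B_N(u')[\Xi']$.

The functions $\EE[\Xi_\alpha\Xi'_\beta|u]$, indexed by pairs of coordinates, are bounded in $L^2(\nu)$. From any sequence $h\to0$ we extract one along which they all converge weakly, and we call $\cC(u)$ the symmetric part of the limit matrix. Then
\begin{equation}\label{eq:JC}
J_{h,N}(\nu)\to-\int\Tr\big(B_N(u)\cC(u)\big)\,d\nu .
\end{equation}

For a field $V\in L^2(\nu;L^2_S\oplus\RR)$, put $F_hV=\EE[(\Xi,V(u))\,|\,y]$. The map $F_h$ is a contraction into $L^2(\PP)$. If $V$ is bounded and has finitely many nonzero coordinates, then
\begin{equation}\label{eq:CF}
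\int(V,\cC V)\,d\nu=\lim\EE\,(\Xi,V(u))(\Xi',V(u'))=\lim\EE\,(F_hV)^2 .
\end{equation}
Hence $0\le\cC(u)\le1$ almost surely, and the outer terms of \eqref{eq:CF} agree for all $V$, by density. Call $V$ invisible if $F_hV\to0$ in $L^2(\PP)$. The invisible fields form a closed subspace, and they satisfy $\cC(u)V(u)=0$ almost surely.

\emph{Step 2: invisible fields.} Let $\Psi_t$ be a one-parameter subgroup of some $U(E_j)$, or the flow $R^{-1}\Phi_tR$ for a fixed $R\in G$. Let $v$ be its generator. We claim that $(v,0)$ is invisible.

By \eqref{eq:quasi}, all the measures $(\Psi_t)_*\nu$ are equivalent to $\nu$. It follows that they tend to $\nu$ in total variation as $t\to0$. Indeed, this continuity holds for $\bar\nu=\int(\Psi_t)_*\nu\,e^{-\pi t^2}dt$, hence for $f\bar\nu$ with $f$ continuous, and by density for $\nu\ll\bar\nu$.

Fix $s$ and put $\ell_s=\exp\big(s(\xi,v(u))-s^2\|v(u)\|^2/2\big)$. By the Cameron--Martin formula, the law of $y$ under $\ell_s\PP$ is that of $u+hsv(u)+h\zeta Y(u)+h\xi$. Given $(u,\zeta)$, the mean of this variable differs by $o(h)$ from $\Psi_{hs}u+h\zeta Y(\Psi_{hs}u)$. Its law is therefore within $o(1)$ in total variation of $Q_{(\Psi_{hs})_*\nu}$, and so of $Q_\nu$. In other words, $\EE[\ell_s|y]\to1$ in $L^1$. As $s\to0$, $(\ell_s-1)/s$ tends to $(\xi,v(u))$ in $L^2$, and neither depends on $h$. Thus $F_h(v,0)\to0$ in $L^1$. It is bounded in $L^4$, which proves the claim.

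By \eqref{eq:Zb}, the fields $(R^{-1}Z_b(Ru),0)$ are invisible as well. So is $(-Y(u),1)$, because a shift of $\Xi$ in this direction does not change $y$.

\emph{Step 3: the range of $\cC$.} Almost surely, every $(v,t)$ in the range of $\cC(u)$ is orthogonal to a countable dense family of these fields. Orthogonality to the rotations of $E_j$ gives $v_j=c_ju_j$ with real $c_j$, because $u_j\neq0$. By \eqref{eq:exchange} and \eqref{eq:kappa}, orthogonality to the fields $R^{-1}Z_b(Ru)$ gives $c_{b-q}-2c_b+c_{b+q}=0$. Hence $c_j$ is an affine function of $j\in S$. The last field gives $t=(Y(u),v)$. The range of $\cC(u)$ thus lies in $\cN(u)$, so $\Tr\cC(u)\le2$, and the lemma follows from \eqref{eq:JC}.
\end{proof}

The operators $B_N(u)$ are uniformly bounded and converge weakly to $B(u)$. We insert Lemma \ref{lem:limit} in \eqref{eq:master} and let $N\to\infty$. For every admissible $Y$, we obtain
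\begin{equation}\label{eq:master2}
\EE\,\KL(\mu_\tau|\mu)\le2\int_0^L\!\!\int\|B(u)|_{\cN(u)}\|\,d\mu_z\,dz .
\end{equation}

\subsection{Role of the conservation laws}\label{sec:conserv}
We now choose $Y$ so that the right-hand side of \eqref{eq:master2} is small. A dot denotes the derivative along $X$. Let
\[
\delta(u)=\sum_{i<j}P_iP_j=\tfrac12\Big(M^2-\sum_jP_j^2\Big),
\]
which is positive $\mu_z$-almost surely. We first check that
\begin{equation}\label{eq:deltadot}
|\dot\delta|\le C\delta\quad\text{on }\cK .
\end{equation}
Let $P_l$ be the largest power and $r^2=M-P_l$, so that $\delta\ge Mr^2/2$. Since $X(u_l)\in E_l$, we have $\|(1-\Pi_l)X(u)\|\le Cr$. With $\sum_j\dot P_j=0$, this gives $\sum_j|\dot P_j|\le Cr^2$, and \eqref{eq:deltadot} follows.

Let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $K\ge1$ and $m\ge2K_0^4K^4$, put
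\[
g(\delta)=\frac{K^2\delta}{1+K\delta}\,\vartheta(K^4\delta),\qquad
\pi(u)=\sum_{i,j<m}(j-i)P_i\,u_j,\qquad
Y(u)=\frac{g(\delta(u))\,\pi(u)}{(H\pi(u),u)} .
\]
The denominator equals $\sum_{i<j<m}(j-i)^2P_iP_j\ge\delta-K_0^4/m$, so it is bounded below where $g\neq0$. We set $Y=0$ elsewhere. This field is admissible, and it satisfies $(Y,u)=0$ and $(HY,u)=g$. Differentiating these two identities along the flow and using \eqref{eq:noether}, we find the restriction of $B(u)$ as follows.

If $Hu\notin L^2$, then $\cN(u)$ is spanned by $(u,0)$, and $B(u)[u,0]=-(u,X(u))=0$.

If $Hu\in L^2$, let $p=(H-\cE/M)u$ and $\dot p=(H-\cE/M)X(u)$. Then $(u,0)$ and $(p,g)$ form an orthogonal basis of $\cN(u)$. For two vectors $(v,t)$ and $(v',t')$ of this basis,
\[
\big(DX(u)(v+tY)-t\dot Y,v'\big)=-(v,\dot v')-t\big[(Y,\dot v')+(\dot Y,v')\big]=-(v,\dot v')-t\,\dot t' .
\]
This vanishes unless both vectors equal $(p,g)$. By \eqref{eq:noether} we have $\|\dot p\|\le C\|p\|$, so \eqref{eq:deltadot} gives
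\begin{equation}\label{eq:Bnorm}
\|B(u)|_{\cN(u)}\|=\frac{|(p,\dot p)+g\dot g|}{\|p\|^2+g^2}\le C\,\frac{\|p\|^2+\delta|gg'|}{\|p\|^2+g^2},
\end{equation}
with $C$ independent of $K$.

Now $\|p\|^2=M^{-1}\sum_{i<j}(j-i)^2P_iP_j\ge\delta/K_0^2$. For $\delta\le2K^{-4}$ we have $\delta|gg'|\le CK^4\delta^2\le C\delta$, and for larger $\delta$ we have $\delta|gg'|=g^2/(1+K\delta)$. Thus \eqref{eq:Bnorm} is bounded uniformly in $K$. Since $g(\delta)\to\infty$ as $K\to\infty$ for each $\delta>0$, it also tends to zero pointwise. Dominated convergence in \eqref{eq:master2} gives $\mu_\tau=\mu$ almost surely. By Steinhaus' theorem again,
\begin{equation}\label{eq:inv}
\mu_z=\mu\qquad\text{for all } z\in\RR .
\end{equation}

\subsection{Equipartition}\label{sec:equip}
By \eqref{eq:inv}, the measure $\mu$ is invariant under each flow $R^{-1}\Phi_zR$. Equation \eqref{eq:Zb} then gives $\int Z_bF\,d\mu=0$ for every smooth function $F$ of finitely many coordinates.

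Let $I\subset S$ be a finite set that contains $b$ and $b\pm q$. Take $F=(\im w_b)\,\psi$, where $\psi\in C_c^\infty((0,\infty)^I)$ is a function of the powers, and let $\Theta=2\kappa_bP_{b-q}P_b^2P_{b+q}$. By \eqref{eq:exchange} and \eqref{eq:kappa}, the $G$-average of $Z_bF$ is $A\psi+\Theta\cD_b\psi$, where $A$ is a continuous function of the powers that does not depend on $\psi$.

The integral of $Z_bF$ also vanishes for the Lebesgue measure on $\bigoplus_{j\in I}E_j$, under which the powers have density proportional to $\varpi=\prod_{j\in I}P_j^{\,j}$. This identifies $A=\varpi^{-1}\cD_b(\varpi\Theta)$. With $\varphi=\Theta\psi$, we conclude that
\begin{equation}\label{eq:ibp}
\int\big(\cD\varphi+\varphi\,\cD\log\varpi\big)\,d\mu=0,\qquad\varphi\in C_c^\infty((0,\infty)^I),
\end{equation}
for $\cD=\cD_b$, and hence for linear combinations of these operators.

Let $a<b$ now be the two smallest elements of $S$, let $c\in S$ be larger, and take $I=S\cap[0,c]$. The operator
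\[
\cD=(c-b)\partial_{P_a}-(c-a)\partial_{P_b}+(b-a)\partial_{P_c}
\]
is such a combination, because its coefficients annihilate the affine functions of the index. Fix $\varphi_0\ge0$ in $C_c^\infty((0,\infty)^2)$ with $\int\varphi_0(P_a,P_b)\,d\mu>0$. We use \eqref{eq:ibp} with $\varphi=\varphi_0(P_a,P_b)P_c$. This is justified by inserting the factors $\vartheta(P_j/\epsilon)$ for $j\in I\setminus\{a,b\}$ and letting $\epsilon\to0$, since the powers are bounded and almost surely positive. We get
\[
(b-a)(1+c)\int\varphi_0\,d\mu\le C\,c\int P_c\,d\mu ,
\]
with $C$ independent of $c$. The mean power of each group in $S$ is thus bounded below by the same positive constant. This contradicts $\sum_cP_c\le K_0^2$, and Theorem \ref{thm:stat} is proved.

\section{Selection of the lowest group}\label{sec:select}
We now prove Theorem \ref{thm:main}. We may suppose that $S=S(u^0)$ is infinite. The chain $(u^n)$ is a Feller chain on the compact set
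\[
\cK'=\{u\in L^2_S: M(u)=M(u^0),\ \cE(u)\le\cE(u^0)\}.
\]
By the martingale law of large numbers, almost surely every limit point of its empirical measures is stationary \cite{breiman}. By Theorem \ref{thm:stat}, the limit points are carried by the finitely many nonempty spheres $\Sigma_j=\cK'\cap E_j$. We must show that those with $j>j_0$ get no weight.

Fix such a $j$, and let $\Pi_W$ be the projection on
\[
W=\bigoplus\{E_k:\ k\in S,\ 0<|k-j|\le j\}.
\]
This space contains all the groups of $S$ below $j$. For $u\in\cK'$ with $\Pi_Wu\ne0$, define the random growth factor
\[
\lambda(u)=\|\Pi_W\Phi_\tau(Ru)\|\big/\|\Pi_Wu\| .
\]
Write $Ru=v+y$ with $y=\Pi_WRu$, and let $\theta$ be an independent uniform phase. By invariance of the Haar measure, $\lambda(u)$ has the law of $\|f(\tau,\theta)\|$, where
\begin{equation}\label{eq:f}
f(z,\theta)=\Pi_W\Phi_z(v+e^{i\theta}y)/\|y\| .
\end{equation}

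\subsection{Small growth factors}
\begin{lemma}\label{lem:small}
There are $C,c>0$, independent of $u$, such that $\PP(\lambda(u)\le\epsilon)\le C\epsilon^c$ for all $\epsilon>0$.
\end{lemma}

\begin{proof}
Fix $R$ and let $F(z,\theta,\theta')=\big(f(z,\theta)-f(z,\theta'),\,y/\|y\|\big)$. The holomorphic extension of the flow is Lipschitz. So $F$ is holomorphic and uniformly bounded on a fixed complex neighborhood of the box $[0,L]\times[0,2\pi]^2$. Moreover, $F(0,0,\pi)=2$.

Cartan's estimate \cite[Lecture 11]{levin} implies the following. If a function is holomorphic and bounded by a given constant near a segment, and has modulus at least one at a point of it, then it has modulus less than $2\epsilon$ on a subset of length at most $C\epsilon^{2c}$. The constants depend only on the bound, the length of the segment and the width of the neighborhood. We apply this on the segments issued from $(0,0,\pi)$ and integrate in polar coordinates. The set $\{|F|\le2\epsilon\}$ in the box then has measure at most $C\epsilon^{2c}$.

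With an independent copy $\theta'$ of $\theta$, Jensen's inequality and the bounded density of $\tau$ give
\[
\PP(\|f(\tau,\theta)\|\le\epsilon)^2\le\PP\big(\|f(\tau,\theta)\|\le\epsilon,\ \|f(\tau,\theta')\|\le\epsilon\big)\le C\epsilon^{2c}.\qedhere
\]
\end{proof}

\subsection{Instability of an excited group}
Let $b_*\ge1$ bound $\|D\Phi_z(u)\|$ for $0\le z\le L$ and $\|u\|^2\le M$. Put $\log_*t=\log\min(t,3b_*)$ and
\[
d(u)=\EE\log_*\lambda(u),
\]
with $d(u)=\log(3b_*)$ if $\Pi_Wu=0$. By Lemma \ref{lem:small}, the function $d$ is bounded. Let $\underline d$ be its lower semicontinuous envelope on $\cK'$.

\begin{lemma}\label{lem:unstable}
We have $\underline d>0$ on $\Sigma_j$, and $\underline d=0$ on $\Sigma_k$ for $k<j$.
\end{lemma}

\begin{proof}
For $k<j$, the invariant sphere $\Sigma_k$ lies in $W$. So $\lambda(u)\to1$ uniformly in $(\tau,R)$ as $u$ approaches $\Sigma_k$, which proves the second statement.

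Let $u\to w\in\Sigma_j$ along a sequence with $\Pi_Wu\neq0$. We may suppose that $\Pi_Wu/\|\Pi_Wu\|$ tends to a unit vector $e\in W$. Put $A=D\Phi_\tau(Rw)$. This real linear map commutes with the rotations $e^{i\theta(H-j)}$, which fix $Rw$. Hence it preserves each space $E_{j-k}\oplus E_{j+k}$, and so $W$. Write $A=A_1+A_2$, with $A_1$ complex linear and $A_2$ antilinear. Since $A$ is symplectic,
\[
\|A_1Re\|^2=1+\|A_2Re\|^2 .
\]
Taylor expansion of \eqref{eq:f} gives, uniformly in $(\tau,R,\theta)$,
\[
f(\tau,\theta)=f_0(\theta)+o(1),\qquad f_0(\theta)=r+e^{i\theta}A_1Re+e^{-i\theta}A_2Re .
\]
The vector $r=\Pi_W\Phi_\tau(v)/\|y\|$ may be large, but it does not depend on $\theta$. We claim that, whatever its value,
\begin{equation}\label{eq:herman}
\frac1{2\pi}\int_0^{2\pi}\log_*\|f_0(\theta)\|\,d\theta\ge\log\|A_1Re\| .
\end{equation}
If $\|r\|>2b_*$, then $\|f_0\|\ge b_*\ge\|A_1Re\|$. Otherwise $\|f_0\|\le3b_*$, and \eqref{eq:herman} follows from the subharmonicity of $\omega\mapsto\log\|A_1Re+\omega r+\omega^2A_2Re\|$.

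For any $\epsilon>0$ we eventually have $\|f_0\|\le\|f\|+\epsilon$. By Lemma \ref{lem:small}, $\EE\log(1+\epsilon/\|f\|)\to0$ as $\epsilon\to0$, uniformly in $u$. Therefore
\begin{equation}\label{eq:gain}
\liminf d(u)\ge\tfrac12\,\EE\log\big(1+\|A_2Re\|^2\big).
\end{equation}
The vector $A_2Re$ is analytic in $\tau$, and its derivative at zero is
\[
-iT(Rw,Re,Rw)=-i\sum_k\Pi_{2j-k}\big[(Rw)^2\,\overline{(Re)_k}\big].
\]
By \eqref{eq:nonzero}, this is nonzero for an open, nonempty set of $R$. So the right-hand side of \eqref{eq:gain} is positive. It is continuous in $(w,e)$, which ranges over a compact set, so it has a positive minimum.
\end{proof}

\subsection{Condensation}
By Lemma \ref{lem:spread}, $\Pi_Wu^n\neq0$ for $n\ge n_0$, almost surely. Since $\|\Pi_Wu^n\|^2\le M$, the sums
\[
\sum_{n_0\le n<N}\log_*\frac{\|\Pi_Wu^{n+1}\|}{\|\Pi_Wu^n\|}
\]
are bounded above as $N\to\infty$. Their terms have conditional means $d(u^n)$, and they have bounded variances by Lemma \ref{lem:small}. The martingale law of large numbers gives $\limsup N^{-1}\sum_{n<N}d(u^n)\le0$. Thus, almost surely, every limit point $\sigma$ of the empirical measures satisfies
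\[
\int\underline d\,d\sigma\le0,
\]
simultaneously for the finitely many choices of $j>j_0$. If the largest $j$ with $\sigma(\Sigma_j)>0$ exceeded $j_0$, this would contradict Lemma \ref{lem:unstable}. Hence $\sigma(\Sigma_{j_0})=1$, and
\[
\frac1N\sum_{n<N}\|(1-\Pi_{j_0})u^n\|^2\to0\quad\text{almost surely.}
\]
Since $E_{j_0}$ is invariant, $\|(1-\Pi_{j_0})u(z)\|\le b_*\|(1-\Pi_{j_0})u^n\|$ for $z_n<z\le z_{n+1}$. Moreover, $z_n/n\to\EE\tau>0$. This proves Theorem \ref{thm:main}.

A bounded nonnegative function whose means tend to zero tends to zero along a set $\mathcal Z$ of density one. Along this set, the first two limits in Corollary \ref{cor:growth} follow from the conservation of $M$ and $\cE$. They imply
\[
\liminf_{z\in\mathcal Z,\ z\to\infty}\|u(z)\|^2_{\cH^s}\ge m^{s-1}(\cE-j_0M)\qquad\text{for every } m\ge j_0,
\]
which gives the third.

\section{Summary}\label{sec:sum}
We analyzed resonant Kerr propagation in a parabolic fiber with infinitely many modes, where the disorder mixes only degenerate modes. A stationary state of finite energy receives no entropy from the high modes, so it is invariant under the deterministic flow. If it occupied several groups, it would have to share its power among infinitely many, which is impossible. Each group above the lowest accessible one is unstable. The power of every finite energy beam therefore condenses in the lowest accessible group, and the excess energy moves to infinitely high modes. This holds almost surely, along a set of ranges of density one, however long the ideal sections are. The rate of condensation, and convergence at all ranges, remain open.

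\appendix
\section{Proof of Lemma \ref{lem:tail}}\label{ap:tail}
Throughout, $N=2^k$ is dyadic and $u$ has law $\mu_z$. The constants may depend on $K_0$, $L$ and $Y$, but not on $h$, $k$ or $z\in[0,L]$. We put
\[
\chi=\xi+\zeta Y(u),\qquad \chi'=\xi'+\zeta'Y(u'),\qquad\eta=\chi'-\chi=(u-u')/h .
\]
Given $u$, the variable $\chi$ is a centered Gaussian with bounded covariance operator. The same holds for $\chi'$ given $u'$. We use no independence between the two replicas.

\subsection{Size of the high modes}
Write $u=\Phi_zv=v+w$, where $v$ has law $\mu$. We use the gain of integrability of random Hermite series, as in \cite{prt}. Given their powers $P_j$, the components $v_j$ are independent and uniform on spheres. If $f$ is the projection of $v$ on any set of groups of index at least $N$, the inequalities of Khintchine and Minkowski give
\begin{equation}\label{eq:khin}
\EE\big[|\wt f(s,x)|^6\,\big|\,P\big]^{1/3}\le C\sum_{j\ge N}P_j\frac{\Pi_j(x,x)}{j+1}\le C\sigma_N^2,\qquad \sigma_N^2=\sum_{j\ge N}\frac{P_j}{j+1}.
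\end{equation}
The energy bound gives $\sum_NN^2\sigma_N^2\le C$. By \eqref{eq:kernel}, the function $\Pi_j(x,x)$ has $L^3$ norm at most $C(j+1)^{1/3}$, so the first inequality in \eqref{eq:khin} also gives
\begin{equation}\label{eq:L6}
\big(\EE\|\wt f\|_6^6\big)^{1/6}\le CN^{-5/6}.
\end{equation}

The remainder $w$ is smoother. Let $\beta_N=\|\Pi_{\ge N}w\|$ and $r_N=\|\rho^{-1}\wt{\Pi_{\ge N}v}\|_6$. The resonance condition gives
\[
\Pi_{\ge N}T(u,u,u)=\Pi_{\ge N}T(\Pi_{\ge N/2}u,\ u,\ u+\Pi_{<N/2}u).
\]
We split the first argument according to $u=v+w$ and test against a function in $L^2$. We apply H\"older's inequality with exponents $(4,4,4,4)$ for $w$. For $v$ we use the exponents $(6,3,4,4)$, and put the weight $\rho$ on the second factor. By \eqref{eq:strich},
\[
\beta_N(z)\le C\int_0^z\big(\beta_{N/2}(z')+r_{N/2}\big)\,dz' .
\]
Gronwall's lemma, applied to the partial sums, gives $\sum_NN^2\beta_N^2\le C+C\sum_NN^2r_N^2$. Since $\rho^{-6}$ is integrable, \eqref{eq:khin} and Minkowski's inequality yield
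\begin{equation}\label{eq:w}
\EE\Big(\sum_NN^2\beta_N^2\Big)^3\le C .
\end{equation}

\subsection{A seminorm at scale $N$}
Define
\[
[f]=\sup\big\{\langle|\wt\phi|\,|\wt f|^3\rangle^{1/3}:\ \phi\in\Pi_{<2N}L^2,\ \|\phi\|_{\cH^1}\le1\big\}.
\]
By H\"older's inequality and \eqref{eq:strich}, for $\phi\in\Pi_{<2N}L^2$ we have
\begin{equation}\label{eq:holder}
\langle|\wt\phi\wt f_1\wt f_2\wt f_3|\rangle\le\|\phi\|_{\cH^1}[f_1][f_2][f_3],\qquad [f]\le C\|f\| .
\end{equation}
Let $\omega=\rho^{-2}(1+\rho^2/N)^{-1}$. Then $\langle|\wt\phi|^2/\omega\rangle\le C\|\phi\|_{\cH^1}^2$ for the same $\phi$, so
\begin{equation}\label{eq:omega}
[f]^6\le C\langle\omega|\wt f|^6\rangle,\qquad\langle\omega\rangle\le Ck .
\end{equation}

We split $\Pi_{<2N}$ into three blocks $\Delta_0,\Delta_1,\Delta_2$, which project on the indices in $[0,N/2)$, $[N/2,N)$ and $[N,2N)$. We call the last two high, and put
\[
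a_k=Nk^{-1/6}\big([\Delta_1u]+[\Delta_2u]\big),
\]
with $a_k'$ defined likewise from $u'$. We estimate $v$ with \eqref{eq:omega} and \eqref{eq:khin}, and $w$ with \eqref{eq:holder} and \eqref{eq:w}. This gives
\begin{equation}\label{eq:ak}
\sum_k\EE\,a_k^2\le C,\qquad\EE\,a_k^6\le C .
\end{equation}
For any block $\Delta$, the Gaussian $\wt{\Delta\chi}(s,x)$ has conditional variance at most $CN$, by \eqref{eq:kernel}. Hence
\begin{equation}\label{eq:noise}
\big(\EE[\Delta\chi]^6\big)^{1/6}\le Ck^{1/6}N^{1/2},\qquad [\Delta\chi]\le Ck^{1/6}N^{1/2}+\gamma,\quad\EE\gamma^2\le C .
\end{equation}
The first bound follows from \eqref{eq:omega}, and it also holds conditionally on $u$. The second follows from the Gaussian Poincar\'e inequality, since $[\,\cdot\,]$ is Lipschitz by \eqref{eq:holder}.

\subsection{The flux at scale $N$}
Let $N\ge2m$ and $\theta=\zeta Y(u)-\zeta'Y(u')$, so that $\xi'-\xi=\eta+\theta$ and $\theta=\Delta_0\theta$. Then
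\begin{equation}\label{eq:scale}
J_{h,2N}-J_{h,N}=\frac1{2h}\,\EE\big((X_{2N}-X_N)(u)-(X_{2N}-X_N)(u'),\ \eta+\theta\big).
\end{equation}

Consider first the pairing with $\theta$. The quantity $((X_{2N}-X_N)(u),\theta)$ is a bounded number of terms, each trilinear in blocks of $u$, with at least one block equal to $\Delta_2$. By the resonance condition, at least two of the three blocks are high. When we take the difference between $u$ and $u'$, one factor becomes a block of $h\eta$, and a high block of $u$ or $u'$ remains. We use the third factor as $\phi$ in \eqref{eq:holder}. By \eqref{eq:ak} and \eqref{eq:noise}, the contribution to \eqref{eq:scale} is at most $Ck^{1/3}N^{-1/2}$.

For the pairing with $\eta$ we use \eqref{eq:twopoint} and the symmetry between the replicas. We get a bounded number of terms $\EE\,Q(u,u;\eta,\eta)$, where
\[
Q(f_1,f_2;f_3,f_4)=\im\Big\langle\wt{\Delta_{i_1}f_1}\ \wt{\Delta_{i_2}f_2}\ \overline{\wt{\Delta_{i_3}f_3}}\ \overline{\wt{\Delta_{i_4}f_4}}\Big\rangle
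\]
and at least one block is $\Delta_2$. By the resonance condition, each pair contains a high block. We may suppose that these are the first and third blocks. We prove two bounds.

\emph{First bound.} We have
\begin{equation}\label{eq:boundB}
\EE|Q(u,u;\eta,\eta)|\le\frac{C\sqrt k}{hN^{3/2}}\big(\EE\,a_k^2+N^{-1/2}\big).
\end{equation}
Indeed, \eqref{eq:holder} with the second factor as $\phi$ gives
\[
|Q(u,u;\eta,\eta)|=h^{-1}|Q(u,u;u-u',\eta)|\le Ch^{-1}k^{1/3}N^{-2}a_k(a_k+a_k')\,[\Delta_{i_4}\eta].
\]
We conclude with \eqref{eq:ak} and the second bound in \eqref{eq:noise}.

\emph{Second bound.} We have
\begin{equation}\label{eq:boundA}
\EE|Q(u,u;\eta,\eta)|\le CN^{-1/12}+C\sqrt k\,hN^{3/2}.
\end{equation}
To see this, we expand
\begin{align*}
Q(u,u;\eta,\eta)={}&Q(u,u;\chi,\chi)-Q(u,u;\chi,\chi')-Q(u,u;\chi',\chi)+Q(u',u';\chi',\chi')\\
&+hQ(\eta,u;\chi',\chi')+hQ(u',\eta;\chi',\chi').
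\end{align*}
By \eqref{eq:holder} and \eqref{eq:noise}, the second line contributes at most $C\sqrt k\,hN^{3/2}$. Up to an exchange of the replicas, each term in the first line is bounded by an expression $|\mathcal B(\Delta\chi^*,\Delta'\chi)|$. Here $\Delta$ and $\Delta'$ are blocks, $\chi^*$ is $\chi$ or $\chi'$, and $\mathcal B$ is the symmetric bilinear form on $\Pi_{<2N}L^2$ given by
\[
\mathcal B(f,g)=\langle\overline F\,\wt f\,\wt g\rangle,\qquad F=\wt{\Delta_{i_1}u}\ \wt{\Delta_{i_2}u}.
\]
By \eqref{eq:strich}, we have $\|\rho F\|_2\le C\|\Delta_{i_1}w\|+C\|\wt{\Delta_{i_1}v}\|_6$. So \eqref{eq:L6} and \eqref{eq:w} give $\EE\|\rho F\|_2^2\le CN^{-5/3}$.

Let $\Gamma=\sqrt N+x_1\partial_2-x_2\partial_1$. This operator commutes with $H$. On each $E_j$ it is normal, with simple eigenvalues $\sqrt N+il$ for integers $l$. Therefore
\[
\EE\|\Gamma^{-1}\Delta\chi^*\|^2\le C\sum_{j<2N}\sum_{l\in\mathbb Z}\frac1{N+l^2}\le C\sqrt N .
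\]
Let $\Psi\in\Pi_{<2N}L^2\otimes\Pi_{<2N}L^2$. We apply \eqref{eq:trace} to $\Psi$, $x\Psi$ and $\nabla_x\Psi$, and use again that $e^{-isH}$ rotates $(x,-i\nabla)$. This gives
\[
\big\|\rho^{-1}\big((\Gamma\otimes1)\wt\Psi\big)(s,x,x)\big\|_2\le C\sqrt N\,\|\Psi\|_{L^2(\RR^4)} .
\]
By duality, the form $\mathcal B(\Gamma\cdot,\cdot)$ has Hilbert--Schmidt norm at most $C\sqrt N\|\rho F\|_2$. This form depends only on $u$, and $\chi$ has bounded covariance given $u$. So the linear functional $\mathcal B(\Gamma\cdot,\Delta'\chi)$ has mean square norm at most $CN\,\EE\|\rho F\|_2^2$. We evaluate it at $\Gamma^{-1}\Delta\chi^*$ and use the Cauchy--Schwarz inequality:
\[
\EE|\mathcal B(\Delta\chi^*,\Delta'\chi)|\le CN^{1/4}N^{1/2}N^{-5/6}=CN^{-1/12}.
\]
This proves \eqref{eq:boundA}.

\subsection{Choice of the noise level}
For fixed $h$, we have $J_{h,N}\to J_h$ as $N\to\infty$, by dominated convergence. So $J_h-J_{h,N_0}$ is the sum of \eqref{eq:scale} over the dyadic $N\ge N_0$. Put
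\[
\alpha_k=\int_0^L\EE\,a_k^2\,dz+2^{-k/2},\qquad \epsilon_n^2=n\sum_{k>n}2^{n-k}\alpha_k .
\]
These numbers do not depend on $h$. By \eqref{eq:ak} we have $\sum_n\epsilon_n^2/n<\infty$, so $\epsilon_n\to0$ along a subsequence. We take $h=\epsilon_nn^{-1/2}2^{-3n/2}$, and use \eqref{eq:boundA} for $k\le n$ and \eqref{eq:boundB} for $k>n$. We obtain
\begin{align*}
\int_0^L|J_h-J_{h,N_0}|(\mu_z)\,dz
&\le CN_0^{-1/12}+C\epsilon_n+\frac C{\epsilon_n}\sum_{k>n}\sqrt{kn}\;2^{-3(k-n)/2}\alpha_k\\
&\le CN_0^{-1/12}+C\epsilon_n .
\end{align*}
Letting $n\to\infty$ along the subsequence proves the lemma.

\section{Proof of Corollary \ref{cor:nls}}\label{ap:nls}
By \eqref{eq:strich}, duality and the Christ--Kiselev lemma \cite{christ}, the Duhamel operator of $H$ on $[0,2\pi]$ maps $L^{4/3}_{z,x}$ into $L^4_{z,x}\cap C_zL^2_x$. Consider data $f$ with $\|f\|^2\le M$. For small $\varepsilon$, a contraction argument solves \eqref{eq:nls} on $[0,2\pi]$, with $\psi=\wt f+O(\varepsilon)$ in this space, and the power is conserved. Since $e^{2\pi iH}=1$, one more substitution in Duhamel's formula gives
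\[
\psi(2\pi)=f+2\pi\varepsilon X(f)+O(\varepsilon^2)=\Phi_{2\pi\varepsilon}(f)+O(\varepsilon^2)\quad\text{in }L^2 .
\]
The map $\Phi_{2\pi\varepsilon}$ has Lipschitz constant at most $e^{C\varepsilon}$ on the ball. By iteration,
\[
\|e^{izH/\varepsilon}\psi(z/\varepsilon)-\Phi_z(f)\|\le C\varepsilon,\qquad0\le z\le L .
\]
The maps $e^{itH}$ commute with $\Phi_z$ and with $G$, and almost surely there are finitely many junctions in $[0,Z]$. Hence $e^{izH/\varepsilon}\psi^\varepsilon(z/\varepsilon)\to u(z)$ in $L^2$, uniformly on $[0,Z]$. The corollary now follows from Theorem \ref{thm:main}.

\end{document}
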